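\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,tikz-cd}
\usepackage[hidelinks]{hyperref}

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{alphacorollary}[alphatheorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\StMod}{StMod}
\newcommand{\Kb}{\mathrm{K}^b}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
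\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\uP}{\underline{\mathcal{P}}}
\newcommand{\uW}{\underline{\mathcal{W}}}
\newcommand{\bG}{\bar\Gamma}

\title{Gluing equivalences of stable module categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a splendid stable equivalence between two blocks of finite groups is the same thing as a compatible system of derived equivalences between their local blocks. Only isomorphism classes need to be compatible: there is no cocycle condition, and no hypothesis on the defect groups. For a block with abelian defect group of any rank, we obtain a stable equivalence with the Brauer correspondent as soon as the centralisers satisfy Brou\'e's conjecture by means of splendid complexes whose one-sided restrictions match. This carries out the gluing half of Rouquier's inductive approach to the conjecture; the lifting half remains open. The proof first glues complexes of $p$-permutation modules in the additive quotient by projectives, and then solves a Maurer--Cartan equation to obtain a complex of modules.
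\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $k$ be an algebraically closed field of characteristic $p$. The stable module category of $G$ can be assembled from those of the $p$-local subgroups of $G$. Building on the subgroup decomposition of Mathew \cite[Corollary~9.16]{Mathew}, Hunt \cite[Theorem~C]{Hunt} made this precise in three ways, one of which is the following.

\begin{theorem*}[Hunt]
If $p$ divides $|G|$, then restriction induces an equivalence of $\infty$-categories
\[\StMod_{kG}\xrightarrow{\ \sim\ }\lim_{P}\,\StMod_{kC_G(P)},\]
where $P$ runs over the fusion category of non-trivial $p$-subgroups of $G$.
\end{theorem*}

The purpose of such a decomposition is to make global objects out of local ones, as has been done for endotrivial modules \cite{Grodal}. The global objects that block theory most needs are equivalences. Brou\'e's conjecture \cite{Broue90} predicts that a block with abelian defect group is derived equivalent to its Brauer correspondent, and Rickard \cite{Rickard} predicts that the equivalence can be chosen \emph{splendid}, that is, given by a complex of $p$-permutation bimodules with diagonal vertices. Rouquier \cite{Rouquier01,Rouquier06} proposed to prove this by induction, in two steps:
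\begin{description}
\item[Gluing] assemble splendid derived equivalences for the centralisers of non-trivial $p$-subgroups into a stable equivalence for $G$.
\item[Lifting] promote that stable equivalence to a derived equivalence.
\end{description}
Once a global complex is available, one can test locally whether it is a stable equivalence \cite{Broue94}, \cite[Theorem~5.6]{Rouquier01}. The difficulty in the first step is to produce the complex. This has been done when the inertial quotient acts freely \cite{Puig}, and for defect groups of rank two or elementary abelian of order eight \cite[Section~6]{Rouquier01}; see also \cite{Linckelmann09,CR}. In \cite{Rouquier06}, Rouquier outlines a general approach, based on a theorem of Bouc and Rouquier that describes $p$-permutation modules modulo projectives as sheaves. Its input is a sheaf, and so includes gluing isomorphisms that satisfy a cocycle condition. We know of no complete proof of a gluing theorem in arbitrary rank, and of no statement that dispenses with those isomorphisms.

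In this paper we prove such a theorem. It does not follow from Hunt's decomposition, for two reasons. Splendid equivalences commute with the Brauer construction, not with restriction. Moreover, an object of a limit of stable module $\infty$-categories involves an infinite hierarchy of coherences, whereas in practice one knows local equivalences only up to isomorphism.

Let $\cO$ be either $k$ or a complete discrete valuation ring of characteristic zero with residue field $k$. Let $\Gamma$ be a finite group with a normal subgroup $K$. For a $p$-subgroup $Q\leq\Gamma$ we put $W(Q)=N_\Gamma(Q)/Q$, and we write $X(Q)$ for the Brauer construction of a complex $X$. We call $Q$ \emph{admissible} if $Q\cap K=1$. The symbol $\simeq$ denotes homotopy equivalence.

A \emph{compatible system} for $(\Gamma,K)$ assigns to each non-trivial admissible $p$-subgroup $Q$ a bounded complex $X_Q$ of $p$-permutation $kW(Q)$-modules, with terms projective over $C_K(Q)$, in such a way that:
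\begin{enumerate}
\item[(C1)] ${}^gX_Q\simeq X_{{}^gQ}$ for all $g\in\Gamma$;
\item[(C2)] $X_Q(R/Q)\simeq X_R$ over $(N_\Gamma(Q)\cap N_\Gamma(R))/R$, whenever $Q\trianglelefteq R$;
\item[(C3)] the complex $\End_{C_K(Q)}(X_Q)$ has cohomology only in degree $0$.
\end{enumerate}
The equivalences in (C1) and (C2) are merely required to exist. Our general result, proved in Section~\ref{sec:gluing}, is:

\begin{alphatheorem}\label{thm:A}
For every compatible system $(X_Q)$ there is a bounded complex $X$ of $p$-permutation $\cO\Gamma$-modules, with terms projective over $K$, such that $X(Q)\simeq X_Q$ for all non-trivial admissible $Q$. It is unique up to isomorphism in the Verdier quotient $\Kb(\perm\cO\Gamma)/\Kb(\proj\cO\Gamma)$. It can be chosen so that every non-trivial vertex of its terms is contained in some $Q$ for which $X_Q$ is not acyclic.
\end{alphatheorem}

When $\Gamma=G\times H$ and $K=G\times1$, condition (C3) holds for any complex that induces a derived equivalence. A \emph{local Rickard system} is a compatible system of such complexes which accounts for each local block exactly once (Definition~\ref{def:local}). In Section~\ref{sec:stable} we deduce a classification:

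\begin{alphatheorem}\label{thm:B}
Let $b$ and $c$ be blocks of $\cO G$ and $\cO H$, with arbitrary defect groups. The Brauer construction induces a bijection between
\begin{enumerate}
\item splendid stable equivalences between $\cO Gb$ and $\cO Hc$, up to isomorphism modulo perfect complexes of bimodules, and
\item local Rickard systems for $(b,c)$, up to homotopy equivalence of each member.
\end{enumerate}
\end{alphatheorem}

The members of a local Rickard system carry actions of normalisers. In the setting of Brou\'e's conjecture these actions can be constructed, and even the bimodule structures need not be compared. Let $b$ be a block of $\cO G$ with non-trivial abelian defect group $D$, let $(D,e)$ be a maximal Brauer pair, and put $H=N_G(D,e)$. Then $\cO He$ is Morita equivalent to the Brauer correspondent of $b$. For $Q\leq D$, let $e_Q$ be the block of $kC_G(Q)$ with $(Q,e_Q)\leq(D,e)$, and let $\Delta Q\leq G\times H$ be the diagonal copy of $Q$. Our main theorem, proved in Section~\ref{sec:abelian}, is:

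\begin{alphatheorem}\label{thm:C}
For each $1\neq Q\leq D$, let $Y_Q$ be a splendid Rickard complex between $kC_G(Q)e_Q$ and $kC_H(Q)e$. Suppose that, as complexes of left modules,
\[{}^hY_Q\simeq Y_{{}^hQ}\quad\text{for }h\in H,\qquad\text{and}\qquad Y_Q(\Delta R)\simeq Y_R\quad\text{for }Q\leq R\leq D.\]
Then there is a splendid stable equivalence $X$ between $\cO Gb$ and $\cO He$ such that $X(\Delta Q)\simeq Y_Q$ as complexes of left modules, for all $Q\neq1$.
\end{alphatheorem}

Both displayed conditions hold for the Brauer constructions of any complex of $p$-permutation bimodules, so they are necessary for the conclusion. We also obtain the reduction that Rouquier's strategy calls for. The lifting property below is an equivariant form of his second step; see Definition~\ref{def:lift}.

\begin{alphacorollary}\label{cor:D}
Suppose that stable equivalences lift at every non-trivial proper subgroup of $D$. Then there is a splendid stable equivalence between $\cO Gb$ and $\cO He$. If they also lift at the trivial subgroup, then Brou\'e's conjecture holds for $b$, in its splendid form.
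\end{alphacorollary}

The proof of Theorem~\ref{thm:A} has three parts. In Section~\ref{sec:square} we decompose the category of $p$-permutation modules by pullback squares, one for each class of $p$-subgroups. In Section~\ref{sec:clean} we show that a complex satisfying (C3) is determined by the isomorphism classes of its Brauer constructions; this is what removes the cocycle condition. Patching then yields a sequence of modules in which $d^2$ only factors through a projective, and in Section~\ref{sec:gluing} we show that the obstructions to correcting it vanish.

\begin{remark}
For $K=1$ and one-dimensional $X_Q$, Theorem~\ref{thm:A} constructs endotrivial modules from compatible characters of normalisers, as in Grodal's formula \cite[Theorem~D]{Grodal}. The analogue of gluing for Grothendieck groups is the description of the trivial source ring by Boltje and Carman \cite{BC}.
\end{remark}

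\section{Notation, conventions, and background}\label{sec:notation}

We let $\pi$ generate the maximal ideal of $\cO$, so that $\pi=0$ if $\cO=k$. We use the same name for a block and for its reduction modulo $\pi$. Modules are finitely generated. Complexes are cohomologically graded, and are bounded except for those built from the algebra $\Lambda$ in Section~\ref{sec:gluing}. A \emph{perfect} complex is one that is homotopy equivalent to a bounded complex of projectives. For complexes, $\Hom$ and $\End$ denote Hom complexes.

A \emph{$p$-permutation module} is a summand of a permutation module. Its \emph{Brauer construction} at a $p$-subgroup $Q$ is the $kW(Q)$-module
\[M(Q)=M^Q\Big/\Big(\pi M^Q+\sum_{P<Q}\Tr_P^QM^P\Big).\]
We use the following facts from \cite{Broue85}; see also \cite[Chapter~5]{Linckelmann18}.
\begin{enumerate}
\item[(P1)] Reduction modulo $\pi$ is a bijection on isomorphism classes of $p$-permutation modules. It preserves indecomposability and vertices, and it commutes with fixed points and with $\Hom$.
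\item[(P2)] We have $(\cO\Omega)(Q)=k[\Omega^Q]$ for a finite $\Gamma$-set $\Omega$. There are natural isomorphisms
\[\Hom_\cO(M,N)(Q)\cong\Hom_k(M(Q),N(Q))\quad\text{and}\quad M(Q)(R/Q)\cong M(R)\ \text{ for }Q\trianglelefteq R.\]
\item[(P3)] If $M$ is indecomposable with vertex $P$, then $M(Q)\neq0$ exactly when $Q$ is subconjugate to $P$, and $M(P)$ is projective.
\end{enumerate}
By the vertices of a module or complex we mean those of its indecomposable summands or terms.

Put $\bG=\Gamma/K$. Let $\cP=\perm(\Gamma,K)$ be the category of $p$-permutation $k\Gamma$-modules that are projective over $K$. These are the modules with admissible vertices, or equivalently the summands of the modules $k\Omega$ with $K$ acting freely on $\Omega$. If $Q$ is admissible, then $N_K(Q)=C_K(Q)$ embeds as a normal subgroup of $W(Q)$, and the Brauer construction is a functor
\[\cP\longrightarrow\perm(W(Q),C_K(Q)).\]
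A $p$-subgroup $R/Q$ of $W(Q)$ is admissible exactly when $R$ is, and then its centraliser in $C_K(Q)$ is $C_K(R)$.

A \emph{family} is a possibly empty set $\cF$ of admissible subgroups that is closed under conjugation and passage to subgroups. Let $\cP_\cF$ be the additive quotient of $\cP$ by the modules with vertices in $\cF$. By Higman's criterion, its morphism spaces are
\[\Hom_\cF(M,N)=\Hom_{k\Gamma}(M,N)\Big/\sum_{P\in\cF}\Tr_P^\Gamma\Hom_{kP}(M,N).\]
Thus $\cP_\emptyset=\cP$, while $\cP_\cF=0$ if $\cF$ contains every admissible subgroup. We write $\uP=\cP_{\{1\}}$ for the quotient by projectives, and use underlining in the same way for other groups. For $Q\notin\cF$, the Brauer construction at $Q$ is defined on $\cP_\cF$. A complex over $\uP$ need not be a complex of modules, but its Brauer constructions at non-trivial subgroups are.

All of these categories are Krull--Schmidt, as are their bounded homotopy categories. A complex is \emph{minimal} if no component of its differential between indecomposable summands is invertible. Every complex is the sum of a minimal complex and of cones of identity maps, and a homotopy equivalence between minimal complexes is an isomorphism.

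\section{A decomposition by Brauer constructions}\label{sec:square}

Let $Q$ be a maximal member of a family $\cG$, and let $\cF$ be obtained from $\cG$ by deleting the conjugates of $Q$. Put $W=W(Q)$ and $\cW=\perm(W,C_K(Q))$. Our substitute for the centraliser decomposition is the following square, whose horizontal functors are the Brauer construction at $Q$:
\begin{equation}\label{eq:square}
\begin{tikzcd}
\cP_\cF\arrow[r]\arrow[d]&\cW\arrow[d]\\
\cP_\cG\arrow[r]&\uW.
\end{tikzcd}
\end{equation}
The next lemma is a form of the Brou\'e correspondence, and shows in particular that the lower functor is defined.

\begin{lemma}\label{lem:square}
For $M,N\in\cP$, the Brauer construction maps the kernel of $\Hom_\cF(M,N)\to\Hom_\cG(M,N)$ isomorphically onto $\Tr_1^W\Hom_k(M(Q),N(Q))$. Hence \eqref{eq:square} induces pullback squares of morphism spaces, with surjective vertical maps.
\end{lemma}

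\begin{proof}
The statement is additive in the module $V=\Hom_k(M,N)$, so we may take $V=k[\Gamma/P]$ with $P$ admissible. Then $V^\Gamma$ is spanned by the orbit sum, which is a sum of transfers from members of a family exactly when $P$ belongs to that family. So the kernel is one-dimensional if $P$ is conjugate to $Q$, and zero otherwise.

The stabiliser in $W$ of a point $gP\in(\Gamma/P)^Q$ is the $p$-group $N_{{}^gP}(Q)/Q$, which is trivial only if ${}^gP=Q$. The space $\Tr_1^WV(Q)$ is spanned by the sums of free orbits, so it vanishes unless $P$ is conjugate to $Q$. In that case $(\Gamma/P)^Q$ is a single free orbit, and one orbit sum maps to the other.
\end{proof}

We now patch complexes, following Milnor's argument for projective modules.

\begin{proposition}\label{prop:patch}
\leavevmode
\begin{enumerate}
\item Let $X'$ and $Y$ be complexes over $\cP_\cG$ and $\cW$ such that $X'(Q)\simeq Y$ over $\uW$. There is a complex $X$ over $\cP_\cF$ with $X\simeq X'$ over $\cP_\cG$ and $X(Q)\simeq Y$ over $\cW$.
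\item Let $X$ and $Y$ be complexes over $\cP_\cF$. Suppose that $f'\colon X\to Y$ in $\Kb(\cP_\cG)$ and $g\colon X(Q)\to Y(Q)$ in $\Kb(\cW)$ agree in $\Kb(\uW)$. Then both are induced by one map in $\Kb(\cP_\cF)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (2) follows from the Mayer--Vietoris sequence of Hom complexes given by Lemma~\ref{lem:square}.

For (1), there is an isomorphism of complexes $X'(Q)\oplus C_1\cong Y\oplus C_2$ over $\uW$, where $C_1$ and $C_2$ are sums of cones of identity maps. For $V\in\cW$, let $\tilde V\in\cP$ be obtained by inflating to $N_\Gamma(Q)$ and inducing to $\Gamma$. Then $V$ is a summand of $\tilde V(Q)$. After adding the same cones to $C_1$ and $C_2$, we may therefore suppose that $C_1$ comes from a contractible complex over $\cP$. The complex $C_2$ comes from a contractible complex over $\cW$. Absorbing these into $X'$ and $Y$, we may assume that $X'(Q)\cong Y$ as complexes over $\uW$.

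Represent the $n$th term of $X'$ by a module $M^n$ with no vertex in $\cG$. The kernel of $\End_\cF(M^n)\to\End_\cG(M^n)$ lies in the radical, so it contains no non-zero idempotent. By Lemma~\ref{lem:square}, $M^n(Q)$ has no non-zero projective summand. The given stable isomorphism therefore comes from an isomorphism $M^n(Q)\oplus L^n\cong Y^n$ with $L^n$ projective.

Put $X^n=M^n\oplus\tilde L^n$. The module $\tilde L^n$ is zero in $\cP_\cG$, and $\tilde L^n(Q)=L^n$ because $(\Gamma/Q)^Q=W$. Thus $X^n$ lifts the $n$th terms of $X'$ and $Y$ compatibly. By Lemma~\ref{lem:square}, the two differentials come from a unique map $X^n\to X^{n+1}$ in $\cP_\cF$, and uniqueness shows that these maps compose to zero.
\end{proof}

For complexes of modules, the following is due to Bouc \cite[Section~6]{Bouc}. We need it in the quotient categories as well.

\begin{lemma}\label{lem:bouc}
Let $\cF\subseteq\cG$ be any families, and let $Z$ be a minimal complex over $\cP_\cF$.
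\begin{enumerate}
\item If $Z(Q)$ is acyclic for all $Q\notin\cG$, then all vertices of $Z$ lie in $\cG$.
\item If $Z(Q)$ has cohomology only in degree $0$ for all $Q\notin\cG$, then the vertices of $Z^n$ lie in $\cG$ for all $n\neq0$.
\end{enumerate}
For $\cF=\emptyset$, the same holds over $\cO$.
\end{lemma}

\begin{proof}
Suppose that (2) fails, and let $P\notin\cG$ be maximal among the vertices of the $Z^n$ with $n\neq0$. By (P3), $Z^n(P)$ is projective for $n\neq0$.

Suppose that $Z^n(P)\neq0$ for some $n>0$, and take the largest such $n$. Then $Z^{n-1}(P)\to Z^n(P)$ is a split surjection. Let $M$ be an indecomposable summand of $Z^n$ with vertex $P$, and choose a section $s\colon M(P)\to Z^{n-1}(P)$ over $M(P)$. As its source is projective, $s$ is a transfer from the trivial group. By Lemma~\ref{lem:square} it is induced by a map $M\to Z^{n-1}$. The composite $M\to Z^{n-1}\to M$ is not nilpotent, so it is invertible. This contradicts minimality.

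Otherwise take the smallest $n<0$ with $Z^n(P)\neq0$, and argue dually, using that projective modules are injective. For (1), let $P$ be maximal among all vertices outside $\cG$, and use the top term of $Z(P)$. The statement over $\cO$ follows from (P1).
\end{proof}

Applying (1) to a cone, with $\cG=\cF$, shows that a map of complexes over $\cP_\cF$ is a homotopy equivalence if its Brauer constructions at all $Q\notin\cF$ are quasi-isomorphisms.

\section{Complexes without local self-extensions}\label{sec:clean}

Our next goal is to show that condition (C3) makes isomorphism a local property. We first compute the Brauer construction of $K$-fixed points; for tensor products of bimodules this is a formula of Boltje and Danz \cite{BD}.

\begin{lemma}\label{lem:formula}
Let $V\in\cP$ and let $\bar P\leq\bG$ be a $p$-subgroup. There is a natural isomorphism
\[V^K(\bar P)\;\cong\;\bigoplus_Q V(Q)^{C_K(Q)},\]
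where $Q$ runs over the $K$-conjugacy classes of admissible subgroups with image $\bar P$.
\end{lemma}

\begin{proof}
An element of $(V^K)^{\bar P}$ is fixed by each $Q$, and transfers from proper subgroups of $\bar P$ are transfers from proper subgroups of $Q$. This defines a natural map from left to right.

To see that it is bijective, take $V=k\Omega$ with $K$ acting freely. The left side has a basis indexed by the $\bar P$-stable $K$-orbits. The stabilisers of the points of such an orbit, taken in the preimage of $\bar P$, form one $K$-conjugacy class of subgroups $Q$ as in the statement. The points fixed by a given $Q$ in this class form one $C_K(Q)$-orbit. So the map takes a basis to a basis.
\end{proof}

\begin{definition}
A pair $(X,Y)$ of complexes over $\cP_\cF$ is \emph{clean} if $\Hom_{C_K(Q)}(X(Q),Y(Q))$ has cohomology only in degree $0$ for every admissible $Q\notin\cF$. We call $X$ clean if $(X,X)$ is.
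\end{definition}

If $(X,Y)$ is clean and $Q\notin\cF$, then $(X(Q),Y(Q))$ is a clean pair over $\perm(W(Q),C_K(Q))$, by (P2).

For $M,N\in\cP$, the $k\bG$-module $\Hom_K(M,N)$ is a $p$-permutation module, and it is projective if $M$ or $N$ is. Hence $\Hom_K$ takes complexes over $\uP$ to complexes over $\underline{\perm}\,k\bG$.

\begin{lemma}\label{lem:concentrated}
\leavevmode
\begin{enumerate}
\item If $(X,Y)$ is clean over $\uP$, then $\Hom_K(X,Y)$ is homotopy equivalent over $\underline{\perm}\,k\bG$ to a module in degree $0$.
\item If $(X,Y)$ is clean over $\cP$, then the maps $X\to Y$ in $\Kb(\cP)$ are the $\bG$-fixed elements of $H^0\Hom_K(X,Y)$, and they surject onto the maps $X\to Y$ in $\Kb(\uP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=\Hom_K(X,Y)$. By Lemma~\ref{lem:formula}, $V(\bar P)$ has cohomology only in degree $0$, for all $\bar P\neq1$ in case (1) and for all $\bar P$ in case (2). Now Lemma~\ref{lem:bouc}(2) gives (1), and in case (2) it shows that $V\simeq H^0V$ as complexes of $k\bG$-modules.

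Since the terms of $X$ are projective over $K$, we have $\Tr_1^K\Hom_k(X,Y)=V$. So the Hom complexes over $\cP$ and $\uP$ are $V^{\bG}$ and $V^{\bG}/\Tr_1^{\bG}V$. We may replace $V$ by $H^0V$ in both, and (2) follows.
\end{proof}

\begin{lemma}\label{lem:extend}
If $(X,Y)$ is clean over $\cP_\cF$ and $\cG\supseteq\cF$, then every map $X\to Y$ in $\Kb(\cP_\cG)$ comes from a map in $\Kb(\cP_\cF)$.
\end{lemma}

\begin{proof}
We may assume that the two families differ by the class of one subgroup $Q$. By Lemma~\ref{lem:concentrated}(2), the image of the given map in $\Kb(\uW)$ lifts to $\Kb(\cW)$. Apply Proposition~\ref{prop:patch}(2).
\end{proof}

\begin{proposition}\label{prop:unique}
Let $X$ and $Y$ be complexes over $\uP$, with $X$ clean. If $X(Q)\simeq Y(Q)$ over $W(Q)$ for every non-trivial admissible $Q$, then $X\simeq Y$.
\end{proposition}

\begin{proof}
We show that $X\simeq Y$ over $\cP_\cF$ for every non-empty family $\cF$, by descending induction. For the largest family there is nothing to prove. In the situation of \eqref{eq:square}, with $Q\neq1$, suppose that $f'\colon X\to Y$ is an equivalence over $\cP_\cG$. Choose any equivalence $\alpha\colon X(Q)\to Y(Q)$ over $\cW$. Then $\alpha^{-1}f'(Q)$ is an automorphism of $X(Q)$ in $\Kb(\uW)$.

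By Lemma~\ref{lem:concentrated}(2), the endomorphism algebra of $X(Q)$ in $\Kb(\cW)$ surjects onto its endomorphism algebra in $\Kb(\uW)$. Units lift along surjections of finite-dimensional algebras, so $\alpha^{-1}f'(Q)$ lifts to an automorphism $u$. By Proposition~\ref{prop:patch}(2), the maps $f'$ and $\alpha u$ come from one map over $\cP_\cF$. It is an equivalence by Lemma~\ref{lem:bouc}.
\end{proof}

\section{Gluing compatible systems}\label{sec:gluing}

We first glue modulo projectives.

\begin{proposition}\label{prop:exist}
For every compatible system there is a clean complex $X$ over $\uP$ with $X(Q)\simeq X_Q$ for all non-trivial admissible $Q$.
\end{proposition}

\begin{proof}
We use descending induction on the family, starting from the zero complex. In the situation of \eqref{eq:square}, with $Q\neq1$, suppose that $X'$ is a complex over $\cP_\cG$ with $X'(R)\simeq X_R$ for all $R\notin\cG$. Let $R/Q$ be a non-trivial admissible subgroup of $W$. Then $R\notin\cG$, so by (C2) we have
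\[X'(Q)(R/Q)\;\simeq\;X_R\;\simeq\;X_Q(R/Q)\qquad\text{over }N_W(R/Q).\]
By (C3), Proposition~\ref{prop:unique} applies to the group $W$, and gives $X'(Q)\simeq X_Q$ over $\uW$. Proposition~\ref{prop:patch}(1) now provides a complex over $\cP_\cF$ with the required Brauer constructions at $Q$ and outside $\cG$. The conjugates of $Q$ are covered by (C1). The final complex is clean by (C3).
\end{proof}

To turn this into a complex of modules we use a version of Drinfeld's differential graded quotient \cite{Drinfeld}. Let $\Lambda$ be the tensor algebra over $\cO$ on the module $\cO\bG$, placed in degree $-1$. Let $\partial$ be the derivation of $\Lambda$ that extends the augmentation $\cO\bG\to\cO$. The group $\bG$ acts on $(\Lambda,\partial)$ diagonally, and $\Lambda^{-n}$ is free over $\cO\bG$ for $n\geq1$. For an $\cO\bG$-module $M$, put
\[h^{-n}(M)=H^{-n}\big((\Lambda\otimes M)^{\bG}\big)\qquad(n\geq0).\]
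These are Tate cohomology groups; in particular $h^0(M)=M^{\bG}/\Tr_1^{\bG}M$. Left multiplication by an element of $\bG\subseteq\Lambda^{-1}$ is an $\cO$-linear contraction of $\Lambda$. Taking its transfer shows that $h^{-n}$ vanishes on projective modules and is annihilated by $|\bG|$, hence by a power of $\pi$.

\begin{proposition}\label{prop:lift}
Every clean complex $\bar X$ over $\uP$ is isomorphic to the image of a complex of $p$-permutation $\cO\Gamma$-modules, whose terms are lifts of those of $\bar X$ plus projective modules.
\end{proposition}

\begin{proof}
Lift the terms of $\bar X$ to a graded $p$-permutation $\cO\Gamma$-module $X$. Let $E=\End_K(X)$, a graded algebra with an action of $\bG$. Then $h^0(E)$ is the algebra of graded $\Gamma$-endomorphisms of $X$ modulo projectives. The functors
\[\Phi_{n,j}=\pi^jh^{-n}/\pi^{j+1}h^{-n}\]
kill projectives and are annihilated by $\pi$. By (P1) they factor through $\underline{\perm}\,k\bG$. Lemma~\ref{lem:concentrated}(1) therefore gives:
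\begin{equation}\label{eq:vanish}
\text{each complex }\Phi_{n,j}(\End_K\bar X)\text{ has cohomology only in degree }0.
\end{equation}

\emph{Step 1: lifting modulo projectives.} Choose $d\in h^0(E^1)$ lifting the differential of $\bar X$. Suppose that $d^2\in\pi^jh^0(E^2)$ with $j\geq1$, as is the case for $j=1$. Since $d$ commutes with $d^2$, the class of $d^2$ in $\Phi_{0,j}(E^2)$ is a cocycle. By \eqref{eq:vanish}, there is $z\in\pi^jh^0(E^1)$ with $d^2\equiv dz+zd$ modulo $\pi^{j+1}$. Then $(d-z)^2\in\pi^{j+1}h^0(E^2)$. After finitely many such corrections, $d^2=0$ in $h^0(E)$.

Represent $d$ by an element of $(E^1)^{\bG}$, so that $d^2$ is a transfer from the trivial group. The graded commutator with $d$ makes each $h^{-n}(E)$ into a complex. Filtering it by powers of $\pi$ and using \eqref{eq:vanish}, we see that its cohomology lies in degree $0$.

\emph{Step 2: the Maurer--Cartan equation.} In the differential graded algebra $(\Lambda\otimes E)^{\bG}$, with differential $\partial$, we seek an element
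\[\delta=\delta_0+\delta_1+\cdots,\qquad\delta_i\in(\Lambda^{-i}\otimes E^{i+1})^{\bG},\qquad\delta_0=d,\]
for which $F=\partial\delta+\delta^2$ vanishes. Write $F_i$ for the component of $F$ in $\Lambda^{-i}\otimes E^{i+2}$. As $d^2$ is a transfer, we can choose $\delta_1$ so that $F_0=\partial\delta_1+d^2=0$.

Suppose that $F_0=\dots=F_{n-1}=0$, with $n\geq1$. The identity $\partial F+[\delta,F]=0$ gives
\[\partial F_n=0\qquad\text{and}\qquad[\delta_0,F_n]=-\partial F_{n+1}.\]
So $F_n$ defines a cocycle of degree $n+2$ in the complex $h^{-n}(E)$. By Step 1 it is a coboundary. That is,
\[F_n=[\delta_0,z]+\partial y,\qquad z\in(\Lambda^{-n}\otimes E^{n+1})^{\bG},\quad\partial z=0,\quad y\in(\Lambda^{-n-1}\otimes E^{n+2})^{\bG}.\]
Replacing $\delta$ by $\delta-z-y$ leaves $F_0,\dots,F_{n-1}$ unchanged and kills $F_n$. The process terminates because $E$ is bounded.

\emph{Step 3: the complex.} The operator $\partial+\delta$ on $\Lambda\otimes X$ is $\Gamma$-linear and squares to zero. In degree $m$, the resulting complex is the sum of $X^m$ and of finitely many modules $\Lambda^{-i}\otimes X^{m+i}$ with $i\geq1$. The latter are projective over $\cO\Gamma$, because $X$ is projective over $K$. The component $X^m\to X^{m+1}$ of the differential is $d$. The subcomplex in degrees at least $m_0$, for any $m_0$ below the degrees of $X$, is therefore a bounded complex with image $\bar X$.
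\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take a minimal model of the complex given by Proposition~\ref{prop:exist}. Its vertices are as required, by Lemma~\ref{lem:bouc}(1). Proposition~\ref{prop:lift} now gives $X$.

Suppose that $X'$ is a second solution. By Proposition~\ref{prop:unique}, there is an equivalence $\bar f\colon X\to X'$ over $\uP$. Put $V=\Hom_K(X,X')$. By Lemmas~\ref{lem:formula} and~\ref{lem:bouc}(2), $V$ is homotopy equivalent to a complex of $p$-permutation $\cO\bG$-modules whose terms are projective, apart from a term $V_0$ in degree $0$. Since the functors $h^{-n}$ kill projectives, the natural map
\[H^0\big((\Lambda\otimes V)^{\bG}\big)\longrightarrow H^0\big(h^0(V/\pi V)\big)=\Hom_{\Kb(\uP)}(X,X')\]
identifies with $h^0(V_0)\to h^0(V_0/\pi V_0)$. This is surjective by (P1). So $\bar f$ lifts to a chain map $f\colon X\to\Lambda\otimes X'$.

Let $X''$ be the subcomplex of $\Lambda\otimes X'$ in degrees at least $m_0$, where $m_0$ lies below the degrees of $X$ and $X'$. The inclusion $X'\to X''$ has a perfect cone. So does $f\colon X\to X''$, by Lemma~\ref{lem:bouc}(1). Hence $X$ and $X'$ are isomorphic in the Verdier quotient.
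\end{proof}

\section{Splendid stable equivalences are local}\label{sec:stable}

From now on $\Gamma=G\times H$ and $K=G\times1$, and we regard bimodules as $\Gamma$-modules by $(g,h)x=gxh^{-1}$. A subgroup $L\leq\Gamma$ is \emph{twisted diagonal} if its projections to $G$ and $H$ are injective. We denote their images by $L_G$ and $L_H$, so that $C_\Gamma(L)=C_G(L_G)\times C_H(L_H)$.

A \emph{splendid stable equivalence} between $\cO Gb$ and $\cO Hc$ is a complex $X$ of $p$-permutation $(\cO Gb,\cO Hc)$-bimodules with twisted diagonal vertices, such that the action maps
\[\cO Gb\longrightarrow\End_H(X)\qquad\text{and}\qquad\cO Hc\longrightarrow\End_G(X)\]
have perfect cones, as complexes of bimodules. Tensoring with $X$ then induces an equivalence of stable module categories, which is of Morita type \cite{Rouquier01}.

Let $A$ and $B$ be finite groups, with central idempotents $e\in kA$ and $f\in kB$. We say that a complex $Y$ of $(kA,kB)$-bimodules is \emph{tilting for $(e,f)$} if it is homotopy equivalent to a complex with terms projective on each side, and the action maps $kAe\to\End_B(Y)$ and $kBf\to\End_A(Y)$ are quasi-isomorphisms. Such a complex induces a derived equivalence between $kAe$ and $kBf$, and determines $e$ and $f$. A contractible complex is tilting for $(0,0)$.

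\begin{definition}\label{def:local}
A \emph{local Rickard system} for $(b,c)$ is a compatible system $(X_L)$ for $(\Gamma,K)$ with the following properties.
\begin{enumerate}
\item If $L$ is not twisted diagonal, then $X_L$ is contractible.
\item If $L$ is twisted diagonal, then the restriction of $X_L$ to $C_G(L_G)\times C_H(L_H)$ is tilting for some pair $(e_L,f_L)$.
\item For each non-trivial $p$-subgroup $P\leq G$, the idempotents $e_L$ are orthogonal with sum $\Br_P(b)$, where $L$ runs over the $(1\times H)$-conjugacy classes of twisted diagonal subgroups with $L_G=P$. The symmetric condition holds for the $f_L$ and $c$.
\end{enumerate}
\end{definition}

Note that (C3) is a consequence of (1) and (2). The following is the local criterion of Brou\'e and Rouquier, in the generality that we need.

\begin{proposition}\label{prop:criterion}
Let $X$ be a complex of $p$-permutation $(\cO Gb,\cO Hc)$-bimodules with twisted diagonal vertices. Then $X$ is a splendid stable equivalence if and only if the $X(L)$ form a local Rickard system for $(b,c)$.
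\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bouc}(1), the map $\cO Gb\to\End_H(X)$ has a perfect cone exactly when its Brauer construction at each non-trivial $p$-subgroup $U\leq G\times G$ is a quasi-isomorphism. Apply Lemma~\ref{lem:formula} to the group $G\times G\times H$, its normal subgroup $H$, and the reduction of $\Hom_\cO(X,X)$. This gives
\begin{equation}\label{eq:end}
\End_H(X)(U)\cong\bigoplus_\lambda\Hom_{C_H(\lambda U)}\big(X(L''),X(L')\big).
\end{equation}
Here $\lambda$ runs over the conjugacy classes of homomorphisms $U\to H$, and $L'$ and $L''$ are the images of $U$ under $(u_1,u_2)\mapsto(u_1,\lambda(u_1,u_2))$ and $(u_1,u_2)\mapsto(u_2,\lambda(u_1,u_2))$. A summand vanishes unless both $L'$ and $L''$ are twisted diagonal. In that case $\lambda$ and the two projections of $U$ have the same kernel, so all three are injective.

For $U=\Delta P$, the map in question is thus the algebra homomorphism
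\begin{equation}\label{eq:action}
kC_G(P)\Br_P(b)\longrightarrow\prod_L\End_{C_H(L_H)}(X(L))
\end{equation}
given by the actions, with $L$ as in Definition~\ref{def:local}(3).

If $X$ is a stable equivalence, then \eqref{eq:action} is a quasi-isomorphism. The identities of its factors define the idempotents $e_L$, and the $f_L$ are obtained symmetrically. Conditions (C1) and (C2) hold for any complex, so the $X(L)$ form a local Rickard system.

Conversely, suppose that they do. Then \eqref{eq:action} is a quasi-isomorphism. A summand of \eqref{eq:end} is acyclic unless $f_{L'}f_{L''}\neq0$. In that case $L'$ and $L''$ are conjugate under $G\times1$, and so $U$ is conjugate to some $\Delta P$. For every other $U$, both \eqref{eq:end} and $(\cO Gb)(U)$ are acyclic. The second action map is treated symmetrically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The map from (1) to (2) is defined by Proposition~\ref{prop:criterion}, and is injective by the uniqueness in Theorem~\ref{thm:A}. Given a local Rickard system, Theorem~\ref{thm:A} realises it by a complex $X$ with twisted diagonal vertices. Since $e_L\Br_{L_G}(b)=e_L$ and $f_L\Br_{L_H}(c)=f_L$, the other block components of $X$ have acyclic Brauer constructions at all non-trivial subgroups. They are perfect by Lemma~\ref{lem:bouc}(1), so $bXc$ realises the same system. It is a stable equivalence by Proposition~\ref{prop:criterion}.
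\end{proof}

Local Rickard systems are defined over $k$. In particular, every splendid stable equivalence over $k$ lifts to $\cO$, up to perfect complexes.

\section{Blocks with abelian defect groups}\label{sec:abelian}

Let $b$, $(D,e)$, $H$ and $e_Q$ be as in the introduction, and put $C=C_G(D)$. We use the following standard facts \cite{AB,Linckelmann18}.
\begin{itemize}
\item The order of $H/C$ is prime to $p$, and $kCe$ has a unique simple module.
\item The idempotent $e$ is a block of $kC_H(Q)$, with defect group $D$, for every $Q\leq D$.
\item Every $b$-Brauer pair is conjugate to some $(Q,e_Q)$. If ${}^g(Q,e_Q)=(R,e_R)$, then conjugation by $g$ agrees on $Q$ with conjugation by an element of $H$.
\end{itemize}

Let $\cD$ be the family of $\Gamma$-conjugates of subgroups of $\Delta D$. As $D\trianglelefteq H\leq G$, each $M\in\cD$ has the form ${}^{(g,1)}\Delta R$ with $R=M_H\leq D$. If $M$ contains $\Delta Q$, then $g\in C_G(Q)$. We also have
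\[N_\Gamma(\Delta Q)=(C_G(Q)\times1)\,\Delta N_H(Q),\]
and this group contains $C_G(Q)\times C_H(Q)$ as a normal subgroup of index prime to $p$.

\begin{definition}
A \emph{splendid Rickard complex} between $kC_G(Q)e_Q$ and $kC_H(Q)e$ is a complex $Y$ of $p$-permutation $k[C_G(Q)\times C_H(Q)]$-modules, with vertices in $\cD$ and with $\Delta Q$ acting trivially, such that $Y(\Delta R)$ is tilting for $(e_R,e)$ whenever $Q\leq R\leq D$.
\end{definition}

This is Rickard's notion, adapted to the pair $(D,e)$ and written in terms of its local consequences \cite[Theorem~4.1]{Rickard}, \cite[Chapter~9]{Linckelmann18}. Triviality of the action of $\Delta Q$ is only a normalisation, since one can replace $Y$ by $Y(\Delta Q)$.

\begin{lemma}\label{lem:system}
Let $(X_M)$ be a compatible system for $(\Gamma,K)$ such that $X_M=0$ for $M\notin\cD$ and $X_{\Delta R}$ is tilting for $(e_R,e)$ for all $1\neq R\leq D$. Then it is a local Rickard system for $(b,e)$.
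\end{lemma}

\begin{proof}
Only Definition~\ref{def:local}(3) needs checking. For $L={}^{(g,1)}\Delta R$ we have $(L_G,e_L)={}^g(R,e_R)$ and $f_L=e$. Every $b$-Brauer pair at a non-trivial subgroup arises in this way. Since $H$ controls fusion, two subgroups $L$ give the same pair exactly when they are conjugate under $1\times H$. This proves the condition for $b$.

Now let $P\leq H$ be a non-trivial $p$-subgroup. If $P\leq D$, then there is one $(G\times1)$-class of subgroups $L\in\cD$ with $L_H=P$, and $\Br_P(e)=e$. Otherwise there is none, and $\Br_P(e)=0$.
\end{proof}

\begin{lemma}\label{lem:top}
A splendid Rickard complex between $kCe$ and itself is homotopy equivalent to a shift of $kCe$.
\end{lemma}

\begin{proof}
The terms of such a complex $Y$ are projective over $(C\times C)/\Delta D$. We may take $Y$ minimal, and then $e$ acts as the identity on both sides. There is only one simple $(kCe,kCe)$-bimodule, so the terms of $Y$ are sums of copies of $kCe$. The differentials are matrices over the radical of $Z(kCe)$. Hence $Y$ is also minimal as a complex of left modules.

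If $Y$ had non-zero terms in more than one degree, an isomorphism between summands of its two extreme terms would give a non-zero class of positive degree in the cohomology of $\End_C(Y)$. So $Y$ is a shift of $(kCe)^m$, and comparing endomorphism algebras gives $m=1$.
\end{proof}

Now let $(Y_Q)$ be as in Theorem~\ref{thm:C}. By Lemma~\ref{lem:top}, we may shift all the $Y_Q$ simultaneously so that $Y_Q(\Delta D)\simeq kCe$ over $C\times C$. Fix $1\neq Q<D$, and put
\[W=W(\Delta Q),\qquad W_0=(C_G(Q)\times C_H(Q))/\Delta Q.\]
For a complex $Y$ over either group, we abbreviate $Y(M/\Delta Q)$ to $Y(M)$.

Let $\cF$ be $\emptyset$ or $\{1\}$. We call a complex $Y$ over $\perm(W_0,C_G(Q))_\cF$ \emph{standard} if the following hold at all admissible subgroups outside $\cF$:
\begin{itemize}
\item $Y(M)$ is acyclic for $M\notin\cD$;
\item $Y(\Delta R)$ is tilting for $(e_R,e)$, and is homotopy equivalent to $Y_R$ as a complex of left modules.
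\end{itemize}
Any two standard complexes form a clean pair. By Lemma~\ref{lem:concentrated}(2), the endomorphism algebra of $Y(\Delta R)$ in the homotopy category of $C_G(R)\times C_H(R)$ is the centre of $kC_H(R)e$. In particular it is local.

\begin{lemma}\label{lem:standard}
Let $Y$ and $Z$ be standard. If $Y(\Delta D)\simeq Z(\Delta D)$ over $N_{W_0}(\Delta D/\Delta Q)$, then $Y\simeq Z$.
\end{lemma}

\begin{proof}
Let $\alpha\colon Y(\Delta D)\to Z(\Delta D)$ be an equivalence. Its source and target vanish modulo projectives, by Lemma~\ref{lem:bouc}(1). Consider the square \eqref{eq:square} for the subgroup $\Delta D/\Delta Q$ and the family of admissible subgroups that do not properly contain one of its conjugates. Proposition~\ref{prop:patch}(2) applies to the pair $(0,\alpha)$. By Lemma~\ref{lem:extend}, we obtain a map $f\colon Y\to Z$ with $f(\Delta D)=\alpha$. In the same way we obtain $g\colon Z\to Y$ with $g(\Delta D)=\alpha^{-1}$.

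The endomorphisms $(gf)(\Delta R)$ and $(fg)(\Delta R)$ induce the identity at $\Delta D$, so they are not nilpotent. They lie in local finite-dimensional algebras, so they are invertible. Thus every Brauer construction of $f$ outside $\cF$ is a quasi-isomorphism, and Lemma~\ref{lem:bouc} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We construct a system $(X_M)$ as in Lemma~\ref{lem:system}, with $X_{\Delta R}\simeq Y_R$ as complexes of left modules. Theorem~\ref{thm:B} then gives the result. We put $X_M=0$ for $M\notin\cD$, and proceed by descending induction on $|M|$, treating one subgroup $\Delta Q$ in each conjugacy class and defining the others by (C1). To begin, let $X_{\Delta D}=kCe$, on which $N_\Gamma(\Delta D)$ acts by $(g,h)x=gxh^{-1}$. This is a projective $kW(\Delta D)$-module, so (C2) holds.

Let $1\neq Q<D$, and suppose that the $X_M$ have been constructed for $|M|>|Q|$. Their restrictions form a compatible system for $(W,C_G(Q))$. By Theorem~\ref{thm:A}, there is a complex $Z$ of $p$-permutation $kW$-modules that realises this system. The restriction of $Z$ to $W_0$ is standard for $\cF=\{1\}$, and $Y_Q$ is standard for $\cF=\emptyset$.

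\emph{Step 1: twisting $Y_Q$.} Put $N_1=N_{C_G(Q)\times C_H(Q)}(\Delta D)/\Delta D$. It contains $N_0=(C\times C)/\Delta D$ as a normal subgroup, with quotient $C_H(Q)/C$ of order prime to $p$. Up to homotopy, $Y_Q(\Delta D)$ and $Z(\Delta D)$ are projective $kN_1$-modules that extend the indecomposable projective $kN_0$-module $kCe$. Their heads are two extensions of one simple module. By Clifford theory they differ by a linear character $\chi$ of $C_H(Q)/C$, and hence so do their projective covers.

Regard $\chi$ as a character of $W_0$ through the second factor, and put $Y=Y_Q\otimes\chi$. This twist fixes $e$ and does not change the left module structures, so $Y$ is standard. By construction $Y(\Delta D)\simeq Z(\Delta D)$ over $N_1$. Lemma~\ref{lem:standard} shows that $Y\simeq\Res_{W_0}Z$ modulo projectives.

\emph{Step 2: invariance.} Let $h\in N_H(Q)$. By the hypotheses of the theorem, ${}^{(h,h)}Y$ is standard for $\cF=\emptyset$. Since $Z$ is defined over $W$, we have
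\[({}^{(h,h)}Y)(\Delta D)\simeq{}^{(h,h)}Z(\Delta D)\simeq Z(\Delta D)\simeq Y(\Delta D)\qquad\text{over }N_1.\]
So ${}^{(h,h)}Y\simeq Y$, by Lemma~\ref{lem:standard}. The elements $(h,h)$ represent all cosets of $W_0$ in $W$.

\emph{Step 3: extending $Y$ to $W$.} Put $U=\Ind_{W_0}^WY$. By Step 2, the restriction of $U$ to $W_0$ is homotopy equivalent to a sum of copies of $Y$. The group $W_0$ contains $C_G(Q)$ and every $p$-subgroup of $W$, so $U$ is clean.

The index of $W_0$ is prime to $p$, so $Z$ is a summand of $\Ind_{W_0}^W\Res_{W_0}Z$. By Step 1, $Z$ is therefore a summand of $U$ modulo projectives. By Lemma~\ref{lem:concentrated}(2), the corresponding idempotent lifts to the finite-dimensional endomorphism algebra of $U$ in $\Kb(\perm kW)$. Let $X_{\Delta Q}$ be the summand of $U$ that it defines. Then $X_{\Delta Q}\simeq Z$ modulo projectives, which gives (C2).

Finally, $Y$ is indecomposable, so $\Res_{W_0}X_{\Delta Q}\simeq Y^m$ for some $m$. Comparing Brauer constructions at $\Delta D$ gives $m=1$. Hence $X_{\Delta Q}$ is tilting for $(e_Q,e)$, and agrees with $Y_Q$ as a complex of left modules. This completes the induction.
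\end{proof}

\begin{remark}
It is enough to have complexes $Y_Q$ for the subgroups $Q\leq D$ of order $p$, provided that ${}^hY_Q\simeq Y_{{}^hQ}$ and $Y_Q(\Delta(QQ'))\simeq Y_{Q'}(\Delta(QQ'))$ as complexes of bimodules. Indeed, for any $1\neq R\leq D$, the complex $Y_R=Y_Q(\Delta R)$ is then independent of the choice of $Q\leq R$ of order $p$, and these complexes satisfy the hypotheses of Theorem~\ref{thm:C}.
\end{remark}

It remains to formulate the lifting step.

\begin{definition}\label{def:lift}
Let $Q<D$ be a proper subgroup, possibly trivial, and put $W=W(\Delta Q)$. A \emph{stable equivalence at $Q$} is a complex $Z$ of $p$-permutation $kW$-modules, whose vertices are images of members of $\cD$, such that $Z(\Delta R)$ is tilting for $(e_R,e)$ whenever $Q<R\leq D$. We say that \emph{stable equivalences lift at $Q$} if every such $Z$ is isomorphic in $\Kb(\perm kW)/\Kb(\proj kW)$ to a complex that is tilting for $(e_Q,e)$.
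\end{definition}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
We repeat the descending induction above, starting from $X_{\Delta D}=kCe$. At a subgroup $Q$, Theorem~\ref{thm:A} glues the complexes already constructed into a stable equivalence $Z$ at $Q$. Let $X_{\Delta Q}$ be a minimal model of a lift of $Z$. It has the same Brauer constructions as $Z$ at all larger subgroups, and its vertices are images of members of $\cD$ by Lemma~\ref{lem:bouc}(1). So the induction continues. Once all non-trivial $Q$ have been treated, Lemma~\ref{lem:system} and Theorem~\ref{thm:B} give the first claim.

One further step, at $Q=1$, gives a splendid Rickard complex between $kGb$ and $kHe$. The cones of its action maps are perfect by Proposition~\ref{prop:criterion} and are acyclic, so they are contractible. The complex therefore lifts to a splendid Rickard equivalence over $\cO$, by \cite[Theorem~5.2]{Rickard}.
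\end{proof}

\begin{remark}
We have not proved Brou\'e's conjecture, nor its stable form. We do not know whether stable equivalences always lift, or whether arbitrary splendid Rickard complexes for the centralisers can always be altered so as to satisfy the hypotheses of Theorem~\ref{thm:C}. What we have shown is that nothing beyond those necessary conditions obstructs the passage from the centralisers to a stable equivalence.
\end{remark}

\end{document}
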